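\documentclass{amsart}
\usepackage{amssymb}
\usepackage{enumitem}
\usepackage{hyperref}
\usepackage{thm-restate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{convention}[theorem]{Convention}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\from}{\colon\thinspace}
\newcommand{\Homeo}{\operatorname{Homeo}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\idN}{\mathbf{e}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\ta}{\tilde a}
\newcommand{\tb}{\tilde b}
\newcommand{\tg}{\tilde g}

\title{Dehn surgery for lattices acting on boundary spheres}
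\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A lattice in a rank one Lie group acts on the sphere at infinity of the symmetric space. We show that its long Dehn fillings along slopes act faithfully on the same sphere, by actions converging to the standard one. Consequently every nonuniform lattice has a finite index subgroup whose boundary action is not topologically stable, even when the lattice is superrigid.
\end{abstract}

\maketitle

\section{Introduction}

Thurston's hyperbolic Dehn surgery theorem \cite{Thurston} exhibits the holonomy of a cusped hyperbolic $3$--manifold as a limit of representations into $\mathrm{PSL}(2,\C)$, each of which kills a long curve in every cusp. Nothing of the kind happens in the larger rank one Lie groups. Their nonuniform lattices are locally rigid, by Garland--Raghunathan \cite{GR}, and in the quaternionic and octonionic cases they are superrigid \cite{Corlette,GS}. We show that Dehn surgery becomes possible again, in all of these groups, once the lattice may be deformed in the homeomorphism group of the sphere at infinity.

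Let $X$ be a rank one symmetric space of noncompact type and dimension $n+1\ge3$. Let $\Gamma$ be a lattice in $\Isom(X)$, and write $\rho_0$ for its action on $\partial X=S^n$. An action $\rho$ on $S^n$ has $\rho_0$ as a \emph{factor} if some continuous surjection $h\from S^n\to S^n$ satisfies $h\rho(\gamma)=\rho_0(\gamma)h$ for all $\gamma$. One calls $\rho_0$ \emph{topologically stable} if this holds for all $\rho$ in a neighborhood of $\rho_0$ in $\Hom(\Gamma,\Homeo(S^n))$.

If $p\in S^n$ is a cusp point of $\Gamma$, let $N_p$ be the unipotent radical of its stabilizer in $\Isom(X)$. A \emph{slope} at $p$ is an infinite cyclic normal subgroup of the stabilizer $\Gamma_p$ that lies in the center of $N_p$. For a toral cusp of a real hyperbolic manifold, this is any nontrivial cyclic subgroup of $\Gamma_p$. Our result is the following.

\begin{restatable}[Topological Dehn surgery]{theorem}{maintheorem}\label{thm:main}
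Let $\Gamma<\Isom(X)$ be a lattice, and let $p_1,\dots,p_s$, $s\geq 1$, be pairwise inequivalent cusp points. For each $i\in\mathbb N$ choose slopes $Z_{i1},\dots,Z_{is}$ at these points, so that no nontrivial element of $\Gamma$ lies in $Z_{ij}$ for infinitely many $i$. Let $K_i$ be the normal closure of $Z_{i1}\cup\dots\cup Z_{is}$. Then for all large $i$ there is a representation $\rho_i\from\Gamma\to\Homeo(S^n)$ with kernel exactly $K_i$, and these can be chosen so that $\rho_i\to\rho_0$.
\end{restatable}

\begin{corollary}\label{cor:unstable}
If some cusp of $\Gamma$ has a slope, then $\rho_0$ is not topologically stable. In fact it is a limit of actions which admit no equivariant map to $\rho_0$ at all. This applies to a finite index subgroup of every nonuniform lattice in $\Isom(X)$, and to every nonuniform lattice when $X$ is a complex hyperbolic space.
\end{corollary}

Thus local rigidity of cocompact lattices has a counterpart in topological dynamics, recalled below, while local rigidity of nonuniform rank one lattices in general does not.

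\subsection*{History and related results}
Sullivan \cite{Sullivan} proved that convex cocompact Kleinian groups are stable under $C^1$ perturbations. For $C^0$ perturbations, stability of the boundary action was proved by Bowden--Mann \cite{BM} for closed negatively curved manifolds, by Mann--Manning \cite{MM} for hyperbolic groups with sphere boundary, and by Mann--Manning--Weisman \cite{MMW} for all hyperbolic groups. Connell--Islam--Nguyen--Spatzier \cite[Theorem 1.1]{CINS} proved it for cocompact lattices in semisimple Lie groups acting on flag manifolds; see also \cite{Kim,NW}. They conjectured that their statement remains true for nonuniform lattices.

The groups $\mathrm{PSL}(2,\R)$ and $\mathrm{PSL}(2,\C)$ are classical exceptions to this conjecture. For the other rank one groups, the best previous result we know of is the relative stability theorem of Mann--Manning--Weisman \cite{MMWrel}; compare the discussion in \cite[\S1.1]{NW}. It says that a small perturbation has $\rho_0$ as a factor, provided its restriction to each cusp group is already semi-conjugate to the standard action by a map near the identity. In view of \cite{GR}, one might hope that this proviso is automatic when $n\ge3$. Corollary~\ref{cor:unstable} shows that it is not, and that the conjecture fails in every rank one group. We say nothing about irreducible lattices of higher rank.

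The quotients $\Gamma/K_i$ are Dehn fillings in the sense of Osin \cite{Osin} and Groves--Manning \cite{GM}. Boundaries of fillings were studied by Groves--Manning--Sisto \cite{GMS}, who proved that they are $2$--spheres in the setting modeled on hyperbolic $3$--manifolds. For certain reflection groups in higher dimensions, Choi--Lee--Marquis \cite{CLM} realized fillings by deformations in projective geometry. There are also nonpositively curved fillings of real and complex hyperbolic manifolds, originating in the $2\pi$ theorem of Gromov and Thurston; see \cite{Schroeder,HS,FM}. Where such metrics exist, their visual boundaries offer a different and more direct route to actions like ours.

\subsection*{Scope}
In the quaternionic and octonionic cases there are no such metrics. The filled cusp group $\Gamma_p/Z$ is virtually nilpotent but not virtually abelian, so it is not a subgroup of any $\mathrm{CAT}(0)$ group \cite[II.7.8]{BH}. Linear deformations are not available either: by superrigidity, every finite dimensional complex representation of $\Gamma/K_i$ has finite image (compare \cite{Kapovich}). Our proof treats all rank one spaces together, allows torsion, and does not use the theory of group theoretic Dehn filling. We do not decide stability for lattices none of whose cusps has a slope.

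\subsection*{Outline}
The main idea of \cite{MM}, which builds on \cite{BM}, is to regard an action on $S^n$ as a foliated sphere bundle and to identify its leaves through the coarse geodesics they contain. There one starts from an action near $\rho_0$, and a fixed point argument produces the coarse geodesics. We use this correspondence in the opposite direction. We prescribe a family of broken geodesics, which are rerouted whenever they go deep into a cusp. A fixed point argument shows that their asymptote classes are the leaves of a flat sphere bundle, and the holonomy of this bundle is the new action.

Section~\ref{sec:background} contains estimates on geodesics. Section~\ref{sec:model} describes the rerouting in a single horoball. In Section~\ref{sec:flat} we construct the local holonomy maps, by a contraction argument of the kind used to prove the stable manifold theorem. In Section~\ref{sec:holonomy} we assemble them into an action, compute its kernel, and prove the results above.

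\section{Background}\label{sec:background}
We fix coordinates on the boundary and record three standard estimates. See \cite{BH} for the comparison geometry used here.

\subsection{Setup}
Scale $X$ so that its sectional curvatures have maximum $-1$. Put $G=\Isom(X)$ and $S=\partial X$. For $q\in X$, let $d_q$ be the round metric on $S$ given by the angle at $q$, and let $\alpha_q$ be its antipodal map. The action of $G$ on $S$ is smooth, so $d_q$ and $d_{q'}$ are bi-Lipschitz, with constant bounded in terms of $d(q,q')$.

Geodesics are oriented. We write $(a,b)$ for the geodesic with \emph{source} $a\in S$ and \emph{target} $b\in S$. A \emph{vector} is a pair $(q,b)\in X\times S$. Its \emph{ray} is the ray from $q$ to $b$, and its geodesic is $(\alpha_q(b),b)$. Horoballs are closed.

Fix distinct points $\idN,\infty\in S$. The group $N=N_\infty$ acts simply transitively on $S-\{\infty\}$, so we write $S=N\cup\{\infty\}$, with $\idN$ the identity element. Exponential coordinates identify $N$ with a Euclidean space $\fv\oplus\fz$, where $\fz$ is the center and
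\[ (v,w)(v',w')=(v+v',\,w+w'+\tfrac12[v,v']). \]
For real hyperbolic space, $\fv=0$. The pointwise stabilizer $M$ of the geodesic $(\idN,\infty)$ acts on $N$ by orthogonal automorphisms, transitively on the unit sphere of $\fz$. Translation by $t\ge0$ along this geodesic towards $\idN$ acts on $N$ by a linear dilation of norm at most $e^{-t}$, which is a scalar on $\fz$. In particular, given a horoball centered at $\infty$, the geodesic $(\idN,w)$ misses it when $w$ is near $\idN$, and meets it when $w$ is outside some bounded subset of $N$.

\subsection{Estimates on geodesics}

\begin{lemma}\label{lem:contract}
There is a constant $C_1$ with the following property. Suppose $y$ precedes $x$ on $(a,b)$, and $t=d(y,x)$. Then $d_y\le C_1e^{-t}d_x$ on $\{\xi\mid d_x(\xi,b)\le\pi/2\}$, and $d_x\le C_1e^{-t}d_y$ on $\{\xi\mid d_y(\xi,a)\le\pi/2\}$.
\end{lemma}
\begin{proof}
The two statements are symmetric. For the first, we may assume that $(a,b)=(\infty,\idN)$ and that $x$ is a fixed point of this geodesic. The translation taking $y$ to $x$ carries $d_y$ to $d_x$, maps the hemisphere in question into itself, and has Euclidean norm at most $e^{-t}$. On this compact subset of $N$, the metric $d_x$ is bi-Lipschitz to the Euclidean one.
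\end{proof}

\begin{lemma}\label{lem:project}
There is a constant $c$ such that, if a geodesic segment or ray misses the interior of a horoball, then its nearest point projection to the horoball has diameter at most $c$. The same bound holds for any convex set disjoint from the horoball.
\end{lemma}
\begin{proof}
Busemann functions are convex, so it suffices to treat a ray along which the distance to the horoball is nondecreasing. Projections do not increase distances, so we may enlarge the horoball until the ray starts on its boundary. Modulo the stabilizer of the horoball these rays form a compact family, and none ends at the center. This gives the bound. For a convex set, apply it to the segment joining any two of its points.
\end{proof}

Set $c_0=3c+2$.

\begin{lemma}\label{lem:fellow}
There is a constant $C_2$ with the following property. Let $[y,x]\subset(a,b)$ and $[\tilde y,\tilde x]\subset(\ta,\tb)$ be positively oriented segments with $d(y,\tilde y)\le c_0$ and $d(x,\tilde x)\le c_0$. Then for $p\in[y,x]$,
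\begin{gather*}
d_p(a,\ta)\le C_2e^{-d(p,y)},\qquad d_p(b,\tb)\le C_2e^{-d(p,x)},\\
d(p,[\tilde y,\tilde x])\le C_2e^{-\min\{d(p,y),\,d(p,x)\}}.
\end{gather*}
The same holds for rays with a common endpoint $x=\tilde x=b=\tb$, taking $d(p,x)=\infty$.
\end{lemma}
\begin{proof}
By convexity, $p$ is within $c_0$ of a point $\tilde p\in[\tilde y,\tilde x]$. The ray from $p$ to $\ta$ stays within $c_0$ of the ray from $\tilde p$ to $\ta$, so it passes within $2c_0$ of $y$. Comparison with the hyperbolic plane gives the first inequality, and the second is symmetric. The third follows by comparison for the two triangles into which a diagonal cuts the quadrilateral.
\end{proof}

\section{A model for a filled cusp}\label{sec:model}
We first compactify the quotient of $N$ by a central cyclic group to a sphere. We then use this sphere to tell geodesics how to cross a horoball.

For a horoball $H$, let $H^+$ be its closed $1$--neighborhood. Let $H^-\subset H$ be the concentric horoball with $(H^-)^+=H$; we call it the \emph{core} of $H$.

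Fix a horoball $H_*$ centered at $\infty$. Fix a closed Euclidean ball $B\subset N$ centered at $\idN$, so large that $(\idN,w)$ meets $H_*^-$ for every $w\in S-B$. Note that $B=B^{-1}$. Fix $z_*\in\fz$ with norm greater than the diameter of $B$, and put $Z_*=\langle z_*\rangle$. Let $M_*<M$ be the subgroup preserving $Z_*$. A \emph{marked horoball} is a $G$--translate $(H,Z_H)$ of the pair $(H_*,Z_*)$. The stabilizer of $(H_*,Z_*)$ is $N\rtimes M_*$.

\subsection{The filled sphere}
Write points of $N$ as $(v,w+tz_*)$, with $v\in\fv$, $t\in\R$, and $w$ in the orthogonal complement $\fz'$ of $z_*$ in $\fz$. Let $\Sigma$ be the unit sphere of $\C\oplus\fv\oplus\fz'$, which has dimension $n$. Let $\Lambda\subset\Sigma$ be the $(n-2)$--sphere where the first coordinate vanishes. With $\langle v\rangle=(1+|v|^2)^{1/2}$, define $\iota\from N\to\Sigma$ by
\[ \iota=u/|u|,\qquad u(v,w+tz_*)=\big(e^{2\pi it},\,\langle v\rangle v,\,w\big). \]
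This induces a diffeomorphism $N/Z_*\to\Sigma-\Lambda$. It is equivariant for the orthogonal action of $M_*$ on $\Sigma$, in which elements inverting $z_*$ act on $\C$ by conjugation.

\begin{lemma}\label{lem:fade}
The derivative of $\iota$ along any left or right invariant vector field is bounded, and tends to zero at infinity in $N/Z_*$. Consequently:
\begin{enumerate}
\item left multiplication on $N/Z_*$ extends to a continuous action of $N$ on $\Sigma$ fixing $\Lambda$ pointwise;
\item\label{itm:fade} if $\iota(b_i)\to\lambda\in\Lambda$ and $k_i$ is a bounded sequence in $N$, then $\iota(b_ik_i)\to\lambda$.
\end{enumerate}
\end{lemma}
\begin{proof}
At a point with first coordinate $v$, an invariant field has the form $(v_0,w_0\pm\frac12[v,v_0])$. The derivative of $u$ along it is therefore $O(\langle v\rangle)$. Since $|u|^2\ge1+|v|^2+|v|^4\ge\frac34\langle v\rangle^4$, the derivative of $\iota$ is $O(|u|^{-1/2})$. The function $|u|\geq 1$ is proper on $N/Z_*$, which proves the first statement. The others follow by integrating along invariant fields for bounded time.
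\end{proof}

\begin{lemma}\label{lem:f}
There is an $M_*$--equivariant diffeomorphism $f\from\Sigma\to S$ such that $f(\iota(w))=w$ for all $w\in B$.
\end{lemma}
\begin{proof}
As $M_*$--manifolds, $\Sigma$ and $S$ are both the unit sphere of $\R\oplus\fv\oplus\fz$, with $\iota(\idN)$ and $\idN$ corresponding to $(1,0,0)$. For $S$, use the unit tangent sphere at a point of $(\idN,\infty)$. So $\iota|_B$ and the inclusion $B\subset S$ become two equivariant embeddings of a ball in one sphere, agreeing at its center. By polar decomposition, we may change one identification by an equivariant orthogonal map so that their derivatives at the center differ by a positive definite equivariant map. Shrinking $B$ radially and then interpolating linearly in a chart joins them through equivariant embeddings. This isotopy extends to an equivariant isotopy of the sphere, by averaging an extension of its velocity field over $M_*$.
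\end{proof}

Put $\varphi=f\circ\iota\from N\to S$. This map is smooth and $Z_*$--periodic. It is the identity on $B$, and $\varphi^{-1}(B)=Z_*B$.

\subsection{Passages}

\begin{definition}\label{def:passage}
Given $a,b'\in N$ with $a^{-1}b'\notin Z_*$, define $(b,a')=\Pi(a,b')$ by
\begin{equation}\label{eq:passage}
b=a\,\varphi(a^{-1}b'),\qquad a'=b'\,\varphi(b'^{-1}a).
\end{equation}
The \emph{incoming} geodesic $(a,b)$ and the \emph{outgoing} geodesic $(a',b')$ form a \emph{passage} through $H_*$. For $a\in N$ and $\lambda\in\Lambda$, the geodesic $(a,af(\lambda))$ is \emph{trapped} in $H_*$, with \emph{label} $\lambda$.
\end{definition}

These notions are invariant under $N\rtimes M_*$, which acts on labels through $M_*$. So they make sense for every marked horoball $(H,Z_H)$, and are $G$--equivariant. Each marked horoball has its own sphere of labels, on which $Z_H$ acts trivially. When we use \eqref{eq:passage} at $H$, we have identified $(H,Z_H)$ with $(H_*,Z_*)$ by an element of $G$.

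\begin{lemma}\label{lem:passage}
Let $H$ be a marked horoball, and let $g$ be a geodesic whose source is not the center of $H$.
\begin{enumerate}
\item\label{itm:outgoing} Either $g$ is trapped, with a unique label, or it is the incoming geodesic of a passage, but not both. In the second case the outgoing geodesics form one $Z_H$--orbit, and each extends to a continuous choice of outgoing geodesic near $g$.
\item\label{itm:shallow} In a passage, either the outgoing geodesic is a $Z_H$--translate of the incoming one, or both meet $H^-$. Trapped geodesics meet $H^-$.
\item\label{itm:trivial} If $a^{-1}b'\in B$ in \eqref{eq:passage}, then both geodesics of the passage equal $(a,b')$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $g=(a,b)$ there is a unique $\sigma(g)\in\Sigma$ with
\begin{equation}\label{eq:sigma}
b=a\,f\big(a^{-1}\sigma(g)\big),
\end{equation}
and it depends continuously on $g$. The geodesic is trapped with label $\lambda$ exactly when $\sigma(g)=\lambda$. It begins a passage with outgoing target $b'$ exactly when $\sigma(g)=\iota(b')$. Replacing $b'$ by $zb'$, with $z\in Z_*$, replaces $a'$ by $za'$. This proves \eqref{itm:outgoing}.

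If $a^{-1}b'\in zB$ with $z\in Z_*$, then \eqref{eq:passage} gives $b'=zb$ and $a'=za$. Otherwise $\varphi(a^{-1}b')$ and $\varphi(b'^{-1}a)$ both lie outside $B$, so both geodesics meet the core. Finally $f(\Lambda)$ is disjoint from $B$. This proves \eqref{itm:shallow} and \eqref{itm:trivial}.
\end{proof}

The outgoing target depends very sensitively on an incoming geodesic that is almost trapped. The map $\Pi$, in contrast, is uniformly well behaved.

\begin{lemma}\label{lem:lip}
There are constants $r_0>0$ and $L\ge2$ with the following property. Let $(a,b)$, $(a',b')$ be a passage through $H$ whose geodesics meet $H^+$. Let $x$ be the first point of $(a,b)$ in $H^+$, and $y$ the last point of $(a',b')$ in $H^+$. Then $\Pi$ is defined and $L$--Lipschitz on
\[ \{\ta\mid d_x(\ta,a)\le r_0\}\times\{\tb'\mid d_y(\tb',b')\le r_0\}, \]
where in both domain and range we use the maximum of $d_x$ on the first factor and $d_y$ on the second. On this set, $b'^{-1}\tb'$ lies in the unit ball of $N$.

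If instead $(a,b)$ is trapped with label $\lambda$, then $\ta\mapsto\ta f(\lambda)$ is $L$--Lipschitz for $d_x$ on the first factor.
\end{lemma}
\begin{proof}
Let $x_*$ be the point where $(\idN,\infty)$ crosses $\partial H_*^+$. By Lemma~\ref{lem:project}, $d(x,ax_*)\le c$ and $d(y,b'x_*)\le c$. So we may use $d_{ax_*}$ and $d_{b'x_*}$ in place of $d_x$ and $d_y$. For small $r_0$ we can then write $\ta=ak$ and $\tb'=b'k'$, with $k,k'$ in a small ball about $\idN$, and distances are uniformly comparable to Euclidean distances in $k$ and $k'$.

Put $w=a^{-1}b'$. Since the geodesics meet $H^+$, the image of $w$ in $N/Z_*$ lies outside a fixed neighborhood of the identity, so $k^{-1}wk'\notin Z_*$. Writing $(\tb,\ta')=\Pi(\ta,\tb')$, we have
\[ a^{-1}\tb=k\,\varphi(k^{-1}wk'),\qquad b'^{-1}\ta'=k'\,\varphi(k'^{-1}w^{-1}k). \]
Differentiating in $k$ and $k'$ involves only derivatives of $\iota$ along invariant fields, the derivative of $f$, and the smooth action on $S$ of a compact subset of $N$. By Lemma~\ref{lem:fade} these derivatives are bounded independently of $w$. In the trapped case we need only differentiate $k\mapsto kf(\lambda)$.
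\end{proof}

\section{Broken geodesics give a flat bundle}\label{sec:flat}
We now apply the rule of Section~\ref{sec:model} in every member of a well separated family of horoballs. The goal is Proposition~\ref{prop:match}: each broken geodesic has exactly one companion starting from any nearby point.

\subsection{Fixing constants}
The following choices depend only on $X$ and the model. Choose $r\in(0,r_0]$ with $Lr\le\frac12$, so small that for any horoball $H$ and geodesic $g=(a,b)$ the following hold.
\begin{enumerate}[label=(r\arabic*)]
\item\label{r1} Suppose $g$ comes within $\frac12$ of $H$, and $x$ is its first or its last point in $H^+$. If $d_x(a,\ta)$ and $d_x(b,\tb)$ are at most $Lr$, then $(\ta,\tb)$ meets $H^+$ near $x$, traveling in nearly the direction of $g$.
\item\label{r2} Suppose $g$ meets $H^+$ in a segment $[x,y]$ and stays at distance at least $\frac12$ from $H^-$. If $d_x(a,\ta)$ and $d_y(b,\tb)$ are at most $r$, then $(\ta,\tb)$ misses $H^-$.
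\end{enumerate}
For \ref{r1}, Lemma~\ref{lem:project} shows that $g$ has a point within $\frac12$ of $H$ at bounded distance from $x$, and we ask that $(\ta,\tb)$ pass within $\frac14$ of that point. For \ref{r2}, the geodesics in question form a compact set modulo the stabilizer of $H$, and missing $H^-$ is an open condition.

Choose $\delta\in(0,1]$ so that, whenever $d(q,q')\le\delta$, the map $\alpha_{q'}$ is $L$--Lipschitz for $d_q$ and is within $\frac12$ of $\alpha_q$ in $d_q$.

Choose a Euclidean ball $B_0$ about $\idN$, so small that $B_0B_0\subset B$, that $B_0BB_0\cap Z_*=\{\idN\}$, and that geodesics with both endpoints in $B_0$ miss $H_*^+$.

Finally we choose a large constant $D$. Write $\widehat H$ for the closed $D$--neighborhood of a horoball $H$. A vector based on $\partial\widehat H$ is \emph{outward} if its ray misses the interior of $\widehat H$. We require the following.
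\begin{enumerate}[label=(D\arabic*)]
\item\label{D1} $LC_1e^{1-D}\le r$, $\ C_2e^{1-D}\le r$, and $D\ge c+4$.
\item\label{D2} Let $q_*$ be the point where $(\idN,\infty)$ crosses $\partial\widehat H_*$. Every outward vector on $\partial\widehat H_*$ based within $c_0$ of $q_*$ has its target in $B_0$.
\end{enumerate}
The targets in \ref{D2} form a bounded set when $D=0$, and increasing $D$ shrinks this set by a dilation. So both conditions can be met.

\begin{convention}\label{conv}
Until Section~\ref{ss:proof}, $\Gamma<G$ is a discrete group, and $\cH$ is a $\Gamma$--invariant set of at least two marked horoballs. We assume that $Z_H<\Gamma$ for all $H\in\cH$, and that distinct members of $\cH$ are at distance at least $3D$. Let $K$ be the normal subgroup generated by the $Z_H$, and let $X_0$ be the complement in $X$ of the interiors of the horoballs $\widehat H$, $H\in\cH$.
\end{convention}

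Each horoball deformation retracts onto its boundary, so $X_0$ is contractible.

\subsection{Trajectories}

\begin{definition}\label{def:trajectory}
Let $v$ be a vector based at $q\in X_0$. A \emph{trajectory} of $v$ is a finite or infinite sequence $g_0,H_1,g_1,H_2,\dots$ of geodesics and members of $\cH$, where $g_0$ is the geodesic of $v$, such that the following hold.
\begin{enumerate}
\item The geodesics $g_{k-1},g_k$ form a passage through $H_k$, and both meet $H_k^+$.
\item Put $y_0=q$, and for $k\ge1$ let $y_k$ be the last point of $g_k$ in $H_k^+$. Then $g_k$ first meets $H_{k+1}^+$ at a point $x_{k+1}$ after $y_k$. The \emph{leg} $[y_k,x_{k+1}]$ misses the cores of all members of $\cH$.
\item A finite sequence ends in one of two ways. It has a \emph{trapped end} if it ends with a horoball $H_{m+1}$ in which $g_m$ is trapped. It has a \emph{free end} if it ends with $g_m$, and the ray of $g_m$ after $y_m$ misses all cores. That ray is then the last leg.
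\end{enumerate}
The trajectory is \emph{safe} if each $g_{k-1}$ comes within $\frac12$ of $H_k$, and each leg stays at distance at least $\frac12$ from all cores.
\end{definition}

By Lemma~\ref{lem:passage}, every vector based in $X_0$ has a \emph{full} trajectory, in which $H_{k+1}$ is always the next member of $\cH$ that $g_k$ meets, and there is a free end only when it meets no further member. Full trajectories are safe.

A vector has many trajectories, for two reasons. First, we can \emph{twist} at $H_k$, by applying an element of $Z_{H_k}$ to $g_k$ and to all later terms. Infinitely many twists at distinct indices make sense, since each term is changed only finitely often. Second, a horoball $H$ is \emph{shallow} for a geodesic that meets $H^+$ but not $H^-$, and shallow horoballs may be either listed or omitted.

There is no other ambiguity. By Lemma~\ref{lem:passage}, we can twist any trajectory so that $g_k=g_{k-1}$ at every shallow $H_k$. Given two trajectories of $v$ in this form, induction shows that after further twists they follow the same geodesics, and differ only in which shallow horoballs they list.

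\begin{definition}
Two trajectories are \emph{parallel} if they list the same sequence of horoballs and, when finite, have free ends with the same target or trapped ends with the same label. We write $v\sim v'$ if $v$ and $v'$ have parallel trajectories.

Two vectors based in $X_0$ are \emph{neighbors} if their base points are at distance at most $1$, or if both are outward vectors on the same horosphere $\partial\widehat H$.
\end{definition}

The relation $\sim$ is reflexive, symmetric and $\Gamma$--invariant. Applying the same twists to two parallel trajectories keeps them parallel.

\begin{lemma}\label{lem:legs}
Let $\ell=[y,x]\subset(a,b)$ and $\tilde\ell\subset(\ta,\tb)$ be positively oriented segments or rays. Suppose that their initial vectors are neighbors, or that they begin where their geodesics leave the same $H^+$. Suppose also that they end where their geodesics enter the same $H'^+$, or are rays with the same target. Here $H,H'\in\cH$. Then Lemma~\ref{lem:fellow} applies to $\ell$ and $\tilde\ell$, and:
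\begin{enumerate}
\item\label{itm:ends} $d_y(b,\tb)\le r$, and $d_x(a,\ta)\le r$ if $\ell$ is a segment;
\item\label{itm:middle} if $H''\in\cH$ is not a horoball at an end of $\ell$, then every point of $\ell\cap H''^+$ is within $\frac14$ of $\tilde\ell$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose the two segments begin by leaving a horoball $H^+$ or $\widehat H$. By Lemma~\ref{lem:project}, their initial points are within $c$ of the projection of $H'^+$, or of the common target, to that horoball. This projection has diameter at most $c$. So in all cases the initial points are within $c_0$ of each other. The same argument applies to the final points. Now $\ell$ has length at least $D-1$, and the points in \eqref{itm:middle} are at least $D-1$ from its ends. The claims follow from Lemma~\ref{lem:fellow} and \ref{D1}, since $r\le\frac14$.
\end{proof}

\begin{lemma}\label{lem:transfer}
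Suppose $v$ and $v'$ are neighbors and $v\sim v'$. Then every safe trajectory of $v$ is parallel to a trajectory of $v'$. In particular, if $v''$ is another neighbor of $v$ with $v\sim v''$, then $v'\sim v''$.
\end{lemma}
\begin{proof}
Let $\theta,\theta'$ be parallel trajectories of $v,v'$, and let $\tau$ be a safe trajectory of $v$. We may twist $\theta$ and $\theta'$ simultaneously. We may also twist $\tau$, since this can be undone at the end. So assume that $\theta$ and $\tau$ keep their geodesic at each shallow horoball, and differ only in which shallow horoballs they list.

Let $H$ be listed in $\tau$ but not in $\theta$. A leg of $\theta$ comes within $\frac12$ of $H$. By Lemma~\ref{lem:legs}\eqref{itm:middle} the corresponding leg of $\theta'$ meets $H^+$, and it meets such horoballs in the same order. As a leg, it misses $H^-$. So we can insert all such horoballs in both $\theta$ and $\theta'$, repeating the geodesics, and the trajectories remain parallel.

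Now let $H_k$ be listed in $\theta$ but not in $\tau$. The geodesic $g_{k-1}=g_k$ of $\theta$ stays at distance at least $\frac12$ from $H_k^-$. Let $\ta$ be the source of the incoming geodesic of $\theta'$ at $H_k$, and let $\tb$ be the target of the outgoing one. By Lemma~\ref{lem:legs}\eqref{itm:ends} and \ref{r2}, the geodesic $(\ta,\tb)$ misses $H_k^-$. Hence $\ta^{-1}\tb\in B$, and by Lemma~\ref{lem:passage}\eqref{itm:trivial} both geodesics of this passage equal $(\ta,\tb)$. So we can delete all such horoballs from both trajectories.

If this turns an infinite list into a finite one, the two last geodesics enter infinitely many common horoballs $H^+$, so they have the same target by Lemma~\ref{lem:fellow}. Thus the resulting trajectories are parallel, and the first is $\tau$. For the last assertion, apply this to $v'$ and $v''$ with the same $\tau$.
\end{proof}

\subsection{Local holonomy}

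\begin{proposition}\label{prop:match}
Let $q,q'\in X_0$ with $d(q,q')\le\delta$. For each $b\in S$ there is exactly one $\tb\in S$ with $(q,b)\sim(q',\tb)$.
\end{proposition}
\begin{proof}
Let $\tau$ be a full trajectory of $(q,b)$, with geodesics $g_k=(a_k,b_k)$ and legs $[y_k,x_{k+1}]$. Let $\cX$ be the set of sequences $(\ta_k,\tb_k)$, indexed like the $g_k$, with
\[ d_{x_{k+1}}(\ta_k,a_k)\le r,\qquad d_{y_k}(\tb_k,b_k)\le r. \]
If $\tau$ has a free end $g_m$, we leave out the coordinate $\ta_m$. The supremum of these coordinate metrics makes $\cX$ a complete metric space.

Let $\Pi_k$ be the map \eqref{eq:passage} at $H_k$. Consider the equations
\begin{equation}\label{eq:system}
\ta_0=\alpha_{q'}(\tb_0),\qquad(\tb_{k-1},\ta_k)=\Pi_k(\ta_{k-1},\tb_k)\quad(k\ge1).
\end{equation}
If $\tau$ is finite, add the equation
\begin{equation}\label{eq:end}
\tb_m=b_m\quad\text{(free end)},\qquad\text{or}\qquad\tb_m=\ta_mf(\lambda)\quad\text{(trapped with label $\lambda$)}.
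\end{equation}
For a free end, the equation for $\ta_m$ serves only to define it. Each coordinate occurs exactly once on the left, so these are the fixed point equations of a map $T$ defined on $\cX$.

We claim that $T$ is a contraction of $\cX$. By Lemma~\ref{lem:lip}, the new $\tb_{k-1}$ is an $L$--Lipschitz function on $\cX$ when measured in $d_{x_k}$, and lies within $Lr$ of $b_{k-1}$. Legs have length at least $D-1$. So by Lemma~\ref{lem:contract}, measuring in $d_{y_{k-1}}$ instead improves both bounds by a factor of $C_1e^{1-D}$. The same reasoning applies to the new $\ta_k$, passing from $d_{y_k}$ to $d_{x_{k+1}}$, and to a trapped end. By the choice of $\delta$, the new $\ta_0$ is $L$--Lipschitz in $d_q$ and lies within $1$ of $a_0$. Passing to $d_{x_1}$ again gains a factor of $C_1e^{1-D}$. By \ref{D1}, $T$ maps $\cX$ into itself with Lipschitz constant at most $r<1$. Hence it has a unique fixed point.

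This fixed point gives a trajectory. Indeed, put $\tg_k=(\ta_k,\tb_k)$. Its endpoints are within $Lr$ of those of $g_k$ in $d_{x_{k+1}}$, and also in $d_{y_k}$ when $k\ge1$. The geodesic $\tg_0$ passes through $q'$. By \ref{r1}, $\tg_k$ meets $H_k^+$, or passes through $q'$ if $k=0$, and afterwards meets $H_{k+1}^+$ if there is one. If one of the resulting legs met a core, then by Lemma~\ref{lem:legs}\eqref{itm:middle} a leg of $\tau$ would come within $\frac14$ of that core, which it does not. So $\tg_0,H_1,\tg_1,\dots$ is a trajectory of $(q',\tb_0)$ parallel to $\tau$.

Conversely, suppose $(q,b)\sim(q',\tb)$. By Lemma~\ref{lem:transfer}, $(q',\tb)$ has a trajectory parallel to $\tau$. Its sequence of endpoints lies in $\cX$ by Lemma~\ref{lem:legs}\eqref{itm:ends}, and satisfies \eqref{eq:system} and \eqref{eq:end}. So it is the fixed point.
\end{proof}

We denote the point given by Proposition~\ref{prop:match} by $h_{q'q}(b)$. Applying Lemma~\ref{lem:fellow} to the first legs gives
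\begin{equation}\label{eq:nearflat}
d_q\big(h_{q'q}(b),b\big)\le C_2\exp\Big(-\inf_{H\in\cH}d(q,H^+)\Big).
\end{equation}
This estimate plays the role of the near flatness property in \cite[Section 3]{MM}.

\begin{proposition}[Continuity]\label{prop:cont}
The map $h_{q'q}\from S\to S$ is continuous.
\end{proposition}
\begin{proof}
Let $b^i\to b$, and keep the notation of the last proof. Since $S$ is compact, it is enough to show that $h_{q'q}(b^i)\to h_{q'q}(b)$ along a subsequence.

Suppose $\tau$ has at least $m$ passages. Its geodesics meet the listed horoballs, and its legs miss all other members of $\cH$. By Lemma~\ref{lem:passage}\eqref{itm:outgoing}, for large $i$ the vector $(q,b^i)$ therefore has a safe trajectory $\tau^i$ that begins with $H_1,\dots,H_m$, and whose geodesics satisfy $g_k^i\to g_k$ for $k\le m$. After $g_m^i$ we continue $\tau^i$ as a full trajectory. If $\tau$ is finite, take $m$ to be its number of passages. Otherwise let $m$ tend slowly to infinity with $i$.

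By Lemma~\ref{lem:transfer}, $(q',h_{q'q}(b^i))$ has a trajectory parallel to $\tau^i$, with geodesics $\tg_k^i=(\ta_k^i,\tb_k^i)$. Pass to a subsequence along which these endpoints converge for each $k$. By Lemma~\ref{lem:legs}\eqref{itm:ends} the limit lies in $\cX$, and by continuity it satisfies \eqref{eq:system}. It will be the fixed point of $T$, as required, once we check \eqref{eq:end} for finite $\tau$.

Suppose $\tau$ has a free end. Its last leg misses every member of $\cH$, so the length of the leg of $\tau^i$ on $g_m^i$ is infinite or tends to infinity. By Lemma~\ref{lem:fellow}, the targets of $\tg_m^i$ and $g_m^i$ have the same limit $b_m$.

Suppose $\tau$ is trapped in $H_{m+1}$ with label $\lambda$. In the notation of \eqref{eq:sigma} at $H_{m+1}$, we have $\sigma(g_m^i)\to\lambda$. If $g_m^i$ is trapped, then $\sigma(\tg_m^i)=\sigma(g_m^i)$. If it is not, then by Lemmas~\ref{lem:legs}\eqref{itm:ends} and~\ref{lem:lip} the two outgoing targets differ by right multiplication by a bounded element of $N$. Lemma~\ref{lem:fade}\eqref{itm:fade} now gives $\sigma(\tg_m^i)\to\lambda$. Passing to the limit in \eqref{eq:sigma}, and using that $N$ fixes $\lambda$, gives \eqref{eq:end}.
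\end{proof}

\section{The holonomy representation}\label{sec:holonomy}
Let $q,q',q''\in X_0$ be pairwise within $\delta$. Lemma~\ref{lem:transfer} and Proposition~\ref{prop:match} give
\begin{equation}\label{eq:cocycle}
h_{qq}=\mathrm{id},\qquad h_{q''q'}h_{q'q}=h_{q''q},\qquad h_{\gamma q',\gamma q}=\gamma h_{q'q}\gamma^{-1}\quad(\gamma\in\Gamma).
\end{equation}
By Proposition~\ref{prop:cont}, these maps are homeomorphisms. For arbitrary $q,q'\in X_0$, define $h_{q'q}$ by composing along a finely subdivided path in $X_0$. The result does not depend on the path, since $X_0$ is simply connected, and \eqref{eq:cocycle} continues to hold.

So $X_0\times S$ is partitioned into \emph{leaves} $\{(q',h_{q'q}(b))\mid q'\in X_0\}$, which are permuted by $\Gamma$. Identifying the set of leaves with the fiber over a point $o\in X_0$, we obtain a representation
\begin{equation}\label{eq:rho}
\rho\from\Gamma\to\Homeo(S),\qquad\rho(\gamma)=h_{o,\gamma o}\circ\gamma.
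\end{equation}
Its kernel consists of the elements that preserve every leaf. We first show that it contains $K$, and then that it is essentially no larger.

\subsection{The slopes act trivially}
Fix $H\in\cH$ and put $W=\partial\widehat H$. Call a vector $v$ based on $W$ \emph{trapped} if its ray meets $H^+$ and its geodesic is trapped in $H$.

For any other vector $v$ based on $W$ we define its \emph{exits}. If the ray of $v$ meets $H^+$, let $g$ be any outgoing geodesic for its passage through $H$. If not, let $g$ be any $Z_H$--translate of the geodesic of $v$. An exit of $v$ is the vector tangent to such a $g$ at its last point in $\widehat H$. The exits of $v$ form one $Z_H$--orbit of outward vectors, and an outward vector is one of its own exits.

\begin{lemma}\label{lem:exits}
Let $v$ and $v'$ be vectors on $W$ lying in the same leaf. Then either both are trapped, with the same label, or neither is trapped and each exit of $v$ is related by $\sim$ to an exit of $v'$.
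\end{lemma}
\begin{proof}
By Lemma~\ref{lem:transfer}, $\sim$ is an equivalence relation on the outward vectors on $W$. Since $W$ is connected, we may therefore assume that the base points are within $\delta$. Then $v$ and $v'$ have parallel trajectories.

If the first listed horoball is $H$, then either both are trapped there with the same label, or removing the first two terms leaves parallel trajectories of exits. Otherwise the rays of $v$ and $v'$ both miss $H^-$. Then each has an exit on its own geodesic, and the given sequences are trajectories of these exits. Translating by $Z_H$ handles the other exits of $v$.
\end{proof}

\begin{lemma}\label{lem:sameexit}
Let $u$ and $v$ be vectors based at the same point of $W$, with $u$ outward. If some exit $u'$ of $v$ satisfies $u'\sim u$, then $v=u$.
\end{lemma}
\begin{proof}
We may assume that $H=H_*$ and that the base point is $q_*$. By Lemma~\ref{lem:legs}, $u'$ is based within $c_0$ of $q_*$. So its target $b'$ lies in $B_0$, by \ref{D2}. Let $(a,b)$ be the geodesic of $v$.

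We claim that the ray of $v$ misses $H^+$, and that $b\in B_0B$. If $v$ is outward, this follows from \ref{D2}. Otherwise the reverse of $v$ is outward, so $a\in B_0$. If the ray met $H^+$, then since $a^{-1}b'\in B$, Lemma~\ref{lem:passage}\eqref{itm:trivial} would give $(a,b)=(a,b')$. But this geodesic misses $H^+$, by the choice of $B_0$. So the ray misses $H^+$. Then all of $(a,b)$ misses $H^+$, and $b\in aB$. This proves the claim.

Thus $u'$ is tangent to the translate of $(a,b)$ by some $z\in Z_*$. Since $z=b'b^{-1}\in B_0BB_0$, this element is trivial. So $u'$ is tangent to the ray of $v$, and every trajectory of $u'$ is also a trajectory of $v$. Hence $v\sim u$, and Proposition~\ref{prop:match} gives $v=u$.
\end{proof}

\begin{proposition}\label{prop:kill}
The kernel of $\rho$ contains $K$.
\end{proposition}
\begin{proof}
Let $z\in Z_H$, let $\mathcal L$ be a leaf, and let $v\in\mathcal L$ be based at $q\in W$.

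Suppose $v$ is trapped. By Lemma~\ref{lem:exits}, the vector of $\mathcal L$ at $zq$ is trapped with the same label. So is $zv$. These two vectors are related by $\sim$ and have the same base point, so they are equal. Hence $z\mathcal L=\mathcal L$.

Otherwise let $u$ be any exit of $v$. By Lemma~\ref{lem:exits}, the vector of $\mathcal L$ at the base point of $u$ has an exit related to $u$. By Lemma~\ref{lem:sameexit}, that vector is $u$. So $\mathcal L$ contains every exit of $v$. It contains both $u$ and $zu$, and again $z\mathcal L=\mathcal L$.
\end{proof}

\subsection{The kernel}

\begin{proposition}\label{prop:kernel}
Let $\gamma\in\ker\rho$. Then some element of $K\gamma$ fixes pointwise the geodesic joining the centers of two members of $\cH$.
\end{proposition}
\begin{proof}
Suppose one trajectory of a vector has a trapped end. Then all its trajectories do, and their final horoballs lie in one $K$--orbit, since twists are by elements of $K$. This orbit is shared by vectors related by $\sim$, so it is constant along a leaf. As $n\ge2$, the sphere $\Lambda$ is nonempty, so there is a trapped vector on $W$. Its leaf is preserved by $\gamma$, and therefore $\gamma H\in KH$. Using Proposition~\ref{prop:kill}, we may multiply by an element of $K$ and assume that $\gamma H=H$.

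Choose $H'\in\cH-\{H\}$ with $d(H,H')$ within $1$ of its infimum. Let $g$ be a geodesic trapped in $H'$ whose source is the center of $H$. Let $u$ be the outward vector tangent to $g$ on $W$, and let $x$ be the first point of $g$ in $H'^+$. By Lemma~\ref{lem:project}, $d(x,H)\le d(H,H')+c$. Outside $H$, the distance to $H$ increases with unit speed along $g$. If $g$ met $H''^+$ before $x$ for a third member $H''$ of $\cH$, we would have
\[ d(H,H'')\le d(H,H')+c-(3D-2)+1<d(H,H')-1, \]
contrary to the choice of $H'$. So the only trajectory of $u$ is the sequence $g,H'$.

The outward vector $\gamma u$ lies in the leaf of $u$. By Lemma~\ref{lem:exits}, $\gamma u\sim zu$ for some $z\in Z_H$. Comparing trajectories gives $\gamma H'=zH'$. Thus $z^{-1}\gamma$ preserves both $H$ and $H'$, so it fixes the geodesic between their centers pointwise.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{ss:proof}
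It remains to apply the construction to a sequence of fillings. We repeat the statement.
\maintheorem*

\begin{proof}
Fix horoballs $O_1,\dots,O_s$ centered at $p_1,\dots,p_s$ whose $\Gamma$--translates are pairwise disjoint or equal, and fix a point $o$ outside all these translates. The group $\Gamma_{p_j}$ preserves every horosphere centered at $p_j$ and acts cocompactly on it \cite{GR}.

Since $M$ is transitive on the unit sphere of $\fz$, and dilations rescale $\fz$, there is a unique horoball $H_{ij}$ centered at $p_j$ for which $(H_{ij},Z_{ij})$ is a marked horoball. This pair is $\Gamma_{p_j}$--invariant, because $Z_{ij}$ is normal in $\Gamma_{p_j}$. By hypothesis and discreteness, the generators of $Z_{ij}$ tend to infinity in $N_{p_j}$. So for large $i$ we have $H_{ij}\subset O_j$, and $d(H_{ij},\partial O_j)\to\infty$.

Let $\cH_i$ be the set of $\Gamma$--translates of the pairs $(H_{ij},Z_{ij})$. For large $i$ it satisfies Convention~\ref{conv}, with $K=K_i$, and the distance from $o$ to its union tends to infinity. Let $\rho_i$ be the representation \eqref{eq:rho} that it determines.

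Fix $\gamma\in\Gamma$, and divide the segment $[o,\gamma o]$ into pieces of length at most $\delta$. For large $i$ this segment lies in $X_0$. By \eqref{eq:nearflat}, the holonomy along each piece converges uniformly to the identity as $i\to\infty$. Hence $\rho_i(\gamma)\to\rho_0(\gamma)$.

By Proposition~\ref{prop:kill}, $K_i\subset\ker\rho_i$. Suppose the inclusion is strict. By Proposition~\ref{prop:kernel}, $\ker\rho_i$ contains a nontrivial element fixing a point of a translate of some $\partial O_j$. By cocompactness on these horospheres, it then contains an element of a certain finite set $F\subset\Gamma-\{1\}$ that does not depend on $i$. But $\rho_0$ is faithful and $\rho_i\to\rho_0$, so for large $i$ no element of $F$ lies in $\ker\rho_i$. Thus $\ker\rho_i=K_i$ for all large $i$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:unstable}]
If $\langle z\rangle$ is a slope, then so is $\langle z^i\rangle$, and Theorem~\ref{thm:main} applies to this sequence. The image of any equivariant map from $\rho_i$ to $\rho_0$ is fixed pointwise by $K_i$. This group contains parabolic elements with different fixed points, so there is no such map.

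For the last statement, recall that $\Gamma\cap N_p$ is a lattice in $N_p$, has finite index in $\Gamma_p$, and meets the center of $N_p$ in a lattice \cite{GR,Raghunathan}. For complex hyperbolic space the center is one dimensional, so this intersection is a slope. In general, $\Gamma$ has a finite index subgroup $\Gamma'$ none of whose elements has a nontrivial root of unity as an eigenvalue in the adjoint representation \cite[Theorem 6.11]{Raghunathan}. Every element of $\Gamma'_p$ has a unipotent power, so it is itself unipotent. Hence $\Gamma'_p<N_p$, and any nontrivial element of $\Gamma'$ in the center of $N_p$ generates a slope for $\Gamma'$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BM} J. Bowden and K. Mann, \emph{$C^0$ stability of boundary actions and inequivalent Anosov flows}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{55} (2022).

\bibitem{BH} M. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

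\bibitem{CLM} S. Choi, G.-S. Lee and L. Marquis, \emph{Convex projective generalized Dehn filling}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{53} (2020).

\bibitem{CINS} C. Connell, M. Islam, T. Nguyen and R. Spatzier, \emph{Boundary actions of lattices and $C^0$ local semi-rigidity}, arXiv:2303.00543.

\bibitem{Corlette} K. Corlette, \emph{Archimedean superrigidity and hyperbolic geometry}, Ann. of Math. \textbf{135} (1992).

\bibitem{FM} K. Fujiwara and J. F. Manning, \emph{$\mathrm{CAT}(0)$ and $\mathrm{CAT}(-1)$ fillings of hyperbolic manifolds}, J. Differential Geom. \textbf{85} (2010).

\bibitem{GR} H. Garland and M. S. Raghunathan, \emph{Fundamental domains for lattices in ($\R$-)rank 1 semisimple Lie groups}, Ann. of Math. \textbf{92} (1970).

\bibitem{GS} M. Gromov and R. Schoen, \emph{Harmonic maps into singular spaces and $p$-adic superrigidity for lattices in groups of rank one}, Publ. Math. IH\'ES \textbf{76} (1992).

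\bibitem{GM} D. Groves and J. F. Manning, \emph{Dehn filling in relatively hyperbolic groups}, Israel J. Math. \textbf{168} (2008).

\bibitem{GMS} D. Groves, J. F. Manning and A. Sisto, \emph{Boundaries of Dehn fillings}, Geom. Topol. \textbf{23} (2019).

\bibitem{HS} C. Hummel and V. Schroeder, \emph{Cusp closing in rank one symmetric spaces}, Invent. Math. \textbf{123} (1996).

\bibitem{Kapovich} M. Kapovich, \emph{Representations of polygons of finite groups}, Geom. Topol. \textbf{9} (2005).

\bibitem{Kim} S. Kim, \emph{Local $C^0$-semi-rigidity of meandering-hyperbolic actions}, arXiv:2607.22216.

\bibitem{MM} K. Mann and J. F. Manning, \emph{Stability for hyperbolic groups acting on boundary spheres}, arXiv:2104.01269.

\bibitem{MMW} K. Mann, J. F. Manning and T. Weisman, \emph{Stability of hyperbolic groups acting on their boundaries}, arXiv:2206.14914.

\bibitem{MMWrel} K. Mann, J. F. Manning and T. Weisman, \emph{Topological stability of relatively hyperbolic groups acting on their boundaries}, preprint, 2024.

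\bibitem{NW} T. Nguyen and T. Weisman, \emph{Stability for boundary actions of cocompact lattices in Euclidean buildings}, arXiv:2607.14668.

\bibitem{Osin} D. Osin, \emph{Peripheral fillings of relatively hyperbolic groups}, Invent. Math. \textbf{167} (2007).

\bibitem{Raghunathan} M. S. Raghunathan, \emph{Discrete subgroups of Lie groups}, Springer, 1972.

\bibitem{Schroeder} V. Schroeder, \emph{A cusp closing theorem}, Proc. Amer. Math. Soc. \textbf{106} (1989).

\bibitem{Sullivan} D. Sullivan, \emph{Quasiconformal homeomorphisms and dynamics II: Structural stability implies hyperbolicity for Kleinian groups}, Acta Math. \textbf{155} (1985).

\bibitem{Thurston} W. P. Thurston, \emph{The geometry and topology of three-manifolds}, Princeton lecture notes, 1979.

\end{thebibliography}

\end{document}
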